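# Asymptotic completeness for three particles with non-quadratic dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for three interacting quantum particles with non-quadratic dispersion laws, on $\mathbb Z^d$ or $\mathbb R^d$, for every $d\ge2$. The interactions are rapidly decreasing and of arbitrary strength, and all energies are allowed. Nothing is assumed about bound states, embedded eigenvalues or threshold resonances of the pairs. The theorem covers discrete Schrödinger operators, the three-particle sectors of the Hubbard and Heisenberg models, gapped graphene, and the relativistic kinetic energy $\sqrt{p^2+m^2}$. The main tool is a subelliptic estimate showing that, far from triple collisions, a wave scattered by one pair is almost never scattered by another.

## 1. Introduction

### 1.1 The problem and previous results

Scattering theory for one particle on a periodic graph is well developed. See Parra–Richard [21] for short-range potentials, and Tadano [24, 25] for long-range potentials on graphene and other lattices. Two interacting particles reduce to one at fixed total momentum. Graf and Schenker [15] proved completeness for two magnons in the Heisenberg model.

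For three or more particles with kinetic energies $p^2/2m$, completeness is classical (Faddeev, Enss, Sigal–Soffer [23], Graf [14], Dereziński; see [9]). The proofs use the quadratic form of the kinetic energy in an essential way. For other dispersion laws, collisions do not conserve the velocity of the centre of mass, and the spectrum of a pair depends nontrivially on its momentum. Completeness beyond two particles is then a long-standing open problem, stated as such in [10], [4, §7.2] and [19].

The best previous results known to me are the following.

- Dereziński [8] and Gérard [12] proved Mourre estimates for restricted classes of dispersive systems.
- Zieliński [26] treated dispersive charge-transfer models, in which the scatterers follow prescribed trajectories.
- Completeness is known in special one-dimensional models: the Heisenberg chain, by Bethe ansatz [3], and $P(\phi)_2$ models at the three-particle level [7].
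- Breeling and Soffer [5] treated the kinetic energy $p^2+|k|$ with a third particle fixed. They proved completeness at negative energies, under spectral assumptions on the subsystems.

We solve the three-body problem in dimensions $d\ge 2$ for rapidly decreasing interactions.

### 1.2 Setting and main theorem

Let $\mathbb X$ be position space and $\mathbb M$ momentum space. We treat two cases together.

*Lattice case.* Here $\mathbb X=\mathbb Z^d$ and $\mathbb M=\mathbb T^d$. Particle $j\in\{1,2,3\}$ has Hilbert space $\ell^2(\mathbb Z^d;\mathbb C^{n_j})$. Its kinetic energy is a Hermitian matrix of trigonometric polynomials
$$h_j(p)=\sum_\alpha\omega_{j\alpha}(p)\pi_{j\alpha}(p).$$
The $\pi_{j\alpha}$ are mutually orthogonal projections with sum $1$. They and the bands $\omega_{j\alpha}$ are real analytic on $\mathbb T^d$.

*Continuum case.* Here $\mathbb X=\mathbb M=\mathbb R^d$, and $h_j=\omega_j(p)$ is real and scalar. It tends to $+\infty$ at infinity, and $\nabla\omega_j$ extends to a bounded holomorphic function on a strip around $\mathbb R^d$.

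In both cases we assume:

> **(H)** For every band $\omega$, the velocity map $p\mapsto\nabla\omega(p)$ has discrete fibres.

The Hamiltonian is
$$H=H_0+V_{12}+V_{13}+V_{23}+V_{123},\qquad H_0=h_1+h_2+h_3 .$$
Each $V_C$ is self-adjoint, acts on the particles in $C$, and commutes with their joint translations. In the continuum it is multiplication by a bounded function that is $O(D^{-\infty})$, where $D=\max_{j,l\in C}|x_j-x_l|$. On the lattice its matrix elements are $O(D^{-\infty})$, and it may also move the particles by a bounded distance.

For a pair $a$ put $H_a=H_0+V_a$. Let $h_a(k)$ be the Hamiltonian of the pair alone at pair momentum $k$, and let $H(K)$ be the fibre of $H$ at total momentum $K$. The projections onto bound pairs and bound triples are
$$P_a=\Big(\int^\oplus 1_{\rm pp}(h_a(k))\,dk\Big)\otimes1,\qquad P=\int^\oplus 1_{\rm pp}(H(K))\,dK .$$
Put $P_0=1$.

**Theorem 1.** *Let $d\ge2$ and assume (H). The channel wave operators*
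$$\Omega_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}P_a,\qquad a\in\{0,12,13,23\},$$
*exist, and for each sign there is an orthogonal decomposition*
$$\operatorname{Ran}(1-P)=\operatorname{Ran}\Omega_0^\pm\oplus\operatorname{Ran}\Omega_{12}^\pm\oplus\operatorname{Ran}\Omega_{13}^\pm\oplus\operatorname{Ran}\Omega_{23}^\pm. \tag{1}$$
*For almost every $K$ the same holds in the fibre, and $H(K)$ has no singular continuous spectrum. Outside a closed countable set, its eigenvalues have finite multiplicity and do not accumulate.*

**Examples.** Hypothesis (H) holds for the following bands.

- $\omega=\sum_\mu t_\mu\cos p_\mu$ with all $t_\mu\neq0$. This covers discrete Schrödinger operators with arbitrary masses. By restriction to symmetry sectors it covers the Bose– and Fermi–Hubbard models. It also covers three magnons in the spin-$\frac12$ XXZ model, since forbidding a hop when either endpoint is occupied by another particle is a finite-range two- and three-body interaction.
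- $\omega=\sqrt{p^2+m^2}$ with $m>0$.
- The bands of the hexagonal Laplacian of [24] with a nonzero staggered potential (see §8).

Some hypothesis on the bands is needed.

**Proposition 2.** *In every dimension there is a lattice Hamiltonian of the above form, with finite-range pair interactions but violating (H), for which completeness fails.*

Theorem 1 does not cover $d=1$, four or more particles, slowly decaying interactions, or conical band crossings such as those of gapless graphene.

### 1.3 Method

We never prove a Mourre estimate for $H$. We prove one for each $H_a$, with unrelated conjugate operators (§3).

A wave scattered by the pair $a$ is smooth along the collision manifolds of $a$, on which the momentum and energy of the pair are constant. The vector fields tangent to the collision manifolds of two different pairs satisfy Hörmander's bracket condition (§4). A second collision at distance $\rho$ therefore has amplitude $O(\rho^{-\kappa})$ for some $\kappa>0$ (§5).

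Any such gain is summable over dyadic scales. Hence the single-scattering terms of Faddeev's expansion describe the motion far from the origin (§6). Enss's incoming/outgoing argument [11] finishes the proof (§7).

The estimate in §5 is a relative of the smoothing theorems for Radon transforms [6, 22]. Its proof borrows the idea of an ideal of multipliers from Kohn [18]. Section 3 uses Atiyah's method for dividing distributions [2], and is in the spirit of the fibred Mourre theory of Gérard and Nier [13].

## 2. Preliminaries

We use two facts about analytic maps. First, a semianalytic set is a countable union of analytic submanifolds on each of which a given analytic map has constant rank. Second, (H) and the constant rank theorem give:

> **(H′)** $\nabla\omega$ never maps a submanifold into a submanifold of smaller dimension.

### 2.1 Fibres

We fix $K$ and drop it from the notation. Momentum space is $\Xi=\{p_1+p_2+p_3=K\}$, and
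$$H_0=\sum_\nu\varepsilon_\nu(\xi)\Pi_\nu(\xi),$$
where $\nu$ selects a band for each particle.

After relabelling the particles, any two distinct pairs are $a=\{1,2\}$ and $b=\{2,3\}$. We then use the coordinates $\xi=(p,q)=(p_1,p_3)$. Suppressing band indices,
$$\varepsilon=\omega_1(p)+\omega_2(K-p-q)+\omega_3(q),$$
$$x=i\nabla_\xi=(x^a,x^b)=(x_1-x_2,\;x_3-x_2),$$
$$v=\nabla\varepsilon=(v^a,v^b)=(\nabla\omega_1-\nabla\omega_2,\;\nabla\omega_3-\nabla\omega_2).$$
We use the norm $|x|^2=\sum_{j<l}|x_j-x_l|^2$. If $|x|\ge r$, at most one of the three distances is $\le r/4$.

Let $H_\bullet$ denote any of $H,H_0,H_a$. The operators $1_{|x|\le r}(H_\bullet+i)^{-1}$ are compact; we call this *local compactness*.

### 2.2 Finite speed

For small $\eta\in\mathbb R^{2d}$, the operator $e^{\eta\cdot x}H_\bullet e^{-\eta\cdot x}-H_\bullet$ is bounded. Hence $\|e^{\eta\cdot x}e^{-itH_\bullet}e^{-\eta\cdot x}\|\le e^{C|t|}$. Decomposing into unit cubes and using Schur's test gives
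$$\|1_{Y}(x)\,e^{-itH_\bullet}\,1_{Y'}(x)\|\le Ce^{C|t|-c\operatorname{dist}(Y,Y')}. \tag{2}$$

Put $D_a(t)=e^{-itH_a}-e^{-itH_0}$. Sums over $a$ or $b$ will run over the three pairs. There is $c_0>0$ such that, for $|t|\le c_0r$,
$$\|D_a(t)1_{|x^a|\ge r}\|=O(r^{-\infty}), \tag{3}$$
$$\Big\|\Big(e^{-itH}-e^{-itH_0}-\sum_aD_a(t)\Big)1_{|x|\ge r}\Big\|=O(r^{-\infty}). \tag{4}$$
Estimate (3) follows from (2) and Duhamel's formula. For (4), split $\{|x|\ge r\}$ into three sets $Y_a$ on which $|x^b|\ge r/4$ for both $b\ne a$. On $Y_a$, the same argument shows that $e^{-itH}-e^{-itH_a}$ and the $D_b(t)$ with $b\ne a$ are $O(r^{-\infty})$.

For $\chi\in C_c^\infty(\mathbb R)$ write $\chi(E)=\int\check\chi(t)e^{-itE}dt$. It follows that (3) and (4) also hold with each $e^{-itH_\bullet}$ replaced by $\chi(H_\bullet)$. Likewise $\|1_Y\chi(H_\bullet)1_{Y'}\|=O(\operatorname{dist}(Y,Y')^{-\infty})$.

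### 2.3 First-order operators

Let $X$ be a real vector field on $\Xi$, bounded with all derivatives. Put $\widehat X=\frac12(X\cdot x+x\cdot X)$. To a family $(X_\nu)$ we associate the operator
$$L=\sum_\nu\Pi_\nu\widehat X_\nu\Pi_\nu,\qquad\text{for which}\quad i[H_0,L]=\sum_\nu(X_\nu\varepsilon_\nu)\Pi_\nu. \tag{5}$$
By Nelson's commutator theorem, $L$ is essentially self-adjoint on rapidly decreasing functions of $x$. For $\zeta\in C_c^\infty$ and $\rho\ge1$,
$$\|L\,\zeta(x/\rho)\|\le C\rho,\qquad\|[L,\zeta(x/\rho)]\|\le C. \tag{6}$$
Consequently, if $\vartheta'\in C_c^\infty(\mathbb R)$, then
$$\|[\vartheta(L/s),\zeta(x/\rho)]\|\le C/s. \tag{7}$$

### 2.4 Scattered waves are smooth along collision manifolds

For the pair $a$ and the band $\nu$, let $\mathcal X_a$ be the set of vector fields
$$X_\nu^{\mu\mu'}=(\partial_{p_\mu}\varepsilon_\nu)\,\partial_{p_{\mu'}}-(\partial_{p_{\mu'}}\varepsilon_\nu)\,\partial_{p_\mu},\qquad1\le\mu<\mu'\le d,$$
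where $p_\mu$ denotes a component of $p$. Where $v^a\neq0$, they span the tangent space of the *collision manifold* $\{q=\text{const},\ \varepsilon_\nu=\text{const}\}$. Its dimension is $d-1\ge1$.

Let $L_a^{\mu\mu'}$ be the associated operators (5). Let $\Lambda_a\ge0$ be the operator of the closed form $\sum\|L_a^{\mu\mu'}u\|^2$, and put
$$N_a(u)=\|(1+\Lambda_a)^{1/2}u\|.$$

The operator $\Lambda_a$ commutes with $H_0$. The $L_a^{\mu\mu'}$ contain only the position variable $x^a$, so $\Lambda_a^mV_a$ is bounded for every $m$. Duhamel's formula gives $\|\Lambda_a^mD_a(t)\|\le C_m|t|$. Interpolating with $\|D_a(t)\|\le2$, we obtain
$$N_a(D_a(t)u)\le C_\delta\langle t\rangle^\delta\|u\|\qquad\text{for every }\delta>0. \tag{8}$$

For $\lambda\ge1$ and $m\in\mathbb N$ define the filter
$$F_a=1-(1-Q)^m,\qquad Q=(1+\lambda^{-2}\Lambda_a)^{-1}.$$
It commutes with $H_0$, and $0\le F_a\le1$. With constants depending on $m$,
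$$N_a(F_au)\le C\lambda\|u\|,\qquad\|[F_a,\zeta(x/\rho)]\|\le C\lambda^{-1}, \tag{9}$$
$$\|(1-F_a)D_a(t)\|+\|D_a(t)(1-F_a)\|\le C\lambda^{-2m}|t|. \tag{10}$$
For the commutator bound, write $Z=\zeta(x/\rho)$. Then
$$[Q,Z]=-\lambda^{-2}\sum_L Q\big(L[L,Z]+[L,Z]L\big)Q,$$
and we use (6) and $\|LQ\|\le\lambda$. The other bounds follow from the spectral theorem and $D_a(t)^*=D_a(-t)$.

## 3. A Mourre estimate for each $H_a$

Let $a=\{1,2\}$. In the relative variable $x^a$,
$$h_a(k)=h_1(p)+h_2(k-p)+U(k).$$
Write $L^2_m=\langle x^a\rangle^{-m}L^2$. Then $U(k):L^2_{-m}\to L^2_m$ is bounded and smooth in $k$, for every $m$.

In this section $\nu$ labels the bands of the pair. For $\theta=(k,e)\in\mathbb M\times\mathbb R$ put
$$f_\nu(\theta,p)=\omega_1(p)+\omega_2(k-p)-e,\qquad \mathsf h_0(\theta)=\sum_\nu f_\nu\Pi_\nu .$$
Let $\mathcal V(\theta)\subset\mathbb R^d$ be the closed convex hull of the following vectors:

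1. $\nabla_kf_\nu(\theta,p)$, at points $p$ where $f_\nu=0$ and $\nabla_pf_\nu=0$;
2. $\langle\psi,\nabla_kh_a(k)\psi\rangle$, where $h_a(k)\psi=e\psi$ and $\|\psi\|=1$.

These are the velocities with which the two particles can travel together. The set $\mathcal V(\theta)$ is compact, and may be empty. The next lemma is what allows us to make no spectral assumptions.

**Lemma 3.** *The set $\Gamma=\{(\theta,u):u\in\mathcal V(\theta)\}$ is contained in a countable union of $d$-dimensional $C^1$ manifolds.*

*Proof.* Call a submanifold $M\ni\theta$ of $\mathbb M\times\mathbb R$ *adapted at $\theta$* if $de-u\cdot dk$ vanishes on $T_\theta M$ for all $u\in\mathcal V(\theta)$. It is enough to test this on vectors of types 1 and 2.

It suffices to find countably many $C^2$ submanifolds such that, at every $\theta$, one of them is adapted. Indeed, $\Gamma$ then lies in the slices of their conormal bundles where the coefficient of $de$ is $1$. These slices are $C^1$ manifolds of dimension $d$.

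Zero-dimensional manifolds are adapted. By induction on dimension, it is therefore enough to take a small connected analytic submanifold $S$ of positive dimension, and to treat its points outside a countable union of analytic submanifolds of lower dimension.

*Step 1: resolution of singularities.* No $f_\nu$ vanishes identically on $S\times\mathbb M$. Otherwise, differentiating along $S$ would show that $\nabla\omega_2$ takes its values in a hyperplane, contrary to (H′). The zeros of $f=\prod f_\nu$ lie over a compact set of $p$. In the continuum we work over a ball containing this set.

Hironaka's theorem [16] gives a proper surjective analytic map $\varpi$ from a manifold onto this region. It is a diffeomorphism over $\{f\ne0\}$, and locally $f\circ\varpi$ is a monomial times a nonvanishing function.

Stratify $\{f\circ\varpi=0\}$ by the number of local branches. Discard the critical values of the projections of the strata to $S$. They form a closed set, contained in a countable union of analytic submanifolds of lower dimension. Over the remaining points there are local coordinates $(\theta,w)$ in which
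$$f_\nu\circ\varpi=(\text{nonvanishing function})\cdot w^{\alpha_\nu}. \tag{11}$$
In particular the zero set of $f_\nu(\theta,\cdot)$ is null. We replace $S$ by small open sets of such points; countably many suffice.

Suppose $f_\nu=0$ and $\nabla_pf_\nu=0$ at $\varpi(\theta,w)$. By (11), $f_\nu(\varpi(\theta',w))=0$ for all nearby $\theta'\in S$. Differentiating gives $d_\theta f_\nu=0$ on $T_\theta S$. This settles the vectors of type 1, for $S$ and all its submanifolds.

*Step 2: a smooth inverse of $\mathsf h_0$.* For $\operatorname{Re}z>1$, regard $|f_\nu|^zf_\nu^{-1}$ as a distribution in $p$, and pull its integral against a test function back by $\varpi$. The Jacobian has constant sign in each coordinate orthant. By (11), integration by parts on each orthant continues the distribution meromorphically to $\operatorname{Re}z>-1$, smoothly in $\theta\in S$.

Let $G_\nu(\theta)$ be the constant Laurent coefficient at $z=0$. It is real, and equals $1/f_\nu$ off the zero set. In the continuum we extend it by $1/f_\nu$ outside the ball; there the identities below need no regularization. Put $G=\sum G_\nu\Pi_\nu$. For large $m$, this is a symmetric Fourier multiplier $L^2_{m-1}\to L^2_{-m+1}$ which is $C^2$ in $\theta\in S$.

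Let $\psi\in L^2$ satisfy $(\mathsf h_0+U)\psi=0$. Then $g=-U\psi$ is smooth in $p$, and $\Pi_\nu g=f_\nu\Pi_\nu\psi$. We claim that, for every derivative $\partial$ along $S$,
$$Gg=\psi,\qquad\langle g,(\partial G)g\rangle=-\langle\psi,(\partial\mathsf h_0)\psi\rangle. \tag{12}$$
Indeed, $|f_\nu|^zf_\nu^{-1}\Pi_\nu g=|f_\nu|^z\Pi_\nu\psi$. Also, pointwise in $p$,
$$\big\langle g,\partial(|f_\nu|^zf_\nu^{-1}\Pi_\nu)g\big\rangle=|f_\nu|^z\Big((z-1)(\partial f_\nu)|\Pi_\nu\psi|^2+2\operatorname{Re}\langle\Pi_\nu\psi,(\partial\Pi_\nu)g\rangle\Big).$$
Both right sides are holomorphic with values in $L^1_{\rm loc}$ for $\operatorname{Re}z>0$, and converge as $z\downarrow0$. So there is no pole, and we may compute with the pointwise inverse $\mathsf h_0^{-1}$. This gives (12).

*Step 3: eigenvectors.* The operator $\Phi(\theta)=1+G(\theta)U(k)$ on $L^2_{-m}$ is $C^2$ in $\theta$. It is the identity plus a compact operator, because one weight is gained and, in the continuum, $1/f_\nu\to0$ at infinity. Let
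$$Y_r=\{\theta\in S:\dim\ker\Phi(\theta)=r\}.$$

We use an elementary fact. Any subset $Y$ of a $C^2$ manifold $S$ is covered by countably many $C^2$ submanifolds in such a way that each $\theta_0\in Y$ lies in one of them, $M$, with the following property: every $C^2$ function vanishing on $Y$ near $\theta_0$ has zero differential on $T_{\theta_0}M$. To see this, take $M=S$ at the points where that works. Near any other point, $Y$ lies in a $C^2$ hypersurface. Countably many such neighbourhoods suffice, and we conclude by induction on the dimension.

Apply this to $Y_r$. Let $\psi$ be a normalized eigenvector at $\theta_0\in Y_r$, and let $g=-U\psi$. By (12) and the symmetry of $G$, we have $\Phi(\theta_0)\psi=0$, and $g$ annihilates the range of $\Phi(\theta_0)$.

Let $J$ be a projection onto that range. Near $\theta_0$, the spaces $\ker J\Phi(\theta)$ form a $C^2$ bundle of rank $r$. Choose a section $\psi(\theta)$ through $\psi$. On $Y_r$ we have $\ker J\Phi=\ker\Phi$, so $\langle g,\Phi(\theta)\psi(\theta)\rangle$ vanishes on $Y_r$. Differentiating along $M$ at $\theta_0$ and using (12),
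$$0=\langle g,(\partial\Phi)\psi\rangle=-\langle g,(\partial G)g\rangle+\langle Gg,(\partial U)\psi\rangle=\langle\psi,\partial(h_a(k)-e)\psi\rangle .$$
Thus $M$ is adapted at $\theta_0$. ∎

**Lemma 4.** *For almost every $K$ and each $a\in\{0,12,13,23\}$, the operator $H_a$ is purely absolutely continuous. For every $E$ outside a countable set there are an open interval $I\ni E$, a constant $c>0$ and an operator $A_a$ of the form (5), such that all iterated commutators of $H_a$ with $A_a$ are bounded and*
$$1_I(H_a)\,i[H_a,A_a]\,1_I(H_a)\ge c\,1_I(H_a). \tag{13}$$

*Proof.* For $a=0$ take $X_\nu=\nabla\varepsilon_\nu$. The analytic functions $\varepsilon_\nu$ are proper and nonconstant, and have countably many critical values.

Let $a=\{1,2\}$. The band projections $\pi_{3\alpha}(q)$ commute with $H_a$. We may therefore construct an operator $A^{(\alpha)}$ for each scalar band $\omega_3=\omega_{3\alpha}$, and take $A_a=\sum\pi_{3\alpha}A^{(\alpha)}\pi_{3\alpha}$. So assume that
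$$H_a=\int^\oplus\mathsf h(q)\,dq,\qquad \mathsf h(q)=h_a(K-q)+\omega_3(q).$$
Call $(q,E)$ *critical* if $\nabla\omega_3(q)\in\mathcal V(K-q,E-\omega_3(q))$.

*For almost every $K$ there are only countably many critical pairs.* By (H), $\mathbb M$ is a countable union of sets on which $\nabla\omega_3$ has a Lipschitz inverse $\varphi_n$. Extend each $\varphi_n$ to a Lipschitz map on $\mathbb R^d$. A critical pair is determined by an index $n$ and a point $(k,e,u)\in\Gamma$ with $k+\varphi_n(u)=K$. By the area formula, almost every fibre of a locally Lipschitz map between $d$-dimensional manifolds is countable. Lemma 3 now gives the claim.

*A local estimate.* For smooth bounded $n(q)\in\mathbb R^d$ and $\gamma(q)\in\mathbb R$, either constant or compactly supported, let $A$ be the operator (5) associated with
$$X_\nu=n(q)\cdot\partial_q+\gamma(q)\,\nabla_p\varepsilon_\nu\cdot\partial_p.$$
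Then $A=\widehat{n\cdot\partial_q}+\int^\oplus B(q)\,dq$, where $B(q)$ is of first order in $x^a$ alone. By (5) and the decay of $U$, all iterated commutators of $H_a$ with $A$ are bounded. The fibre of $i[H_a,A]$ is
$$\mathsf C(q)=n\cdot\nabla_q\mathsf h+i[\mathsf h,B]=\sum_\nu\big(n\cdot\nabla_q\varepsilon_\nu+\gamma|\nabla_p\varepsilon_\nu|^2\big)\Pi_\nu+U',$$
where $U':L^2_{-1}\to L^2_1$ is bounded. It is linear in $(n(q),\gamma(q))$, with coefficients that are norm continuous in $q$.

Suppose $(q_0,E)$ is not critical. By convexity we can choose a constant $n$ with $n\cdot(\nabla\omega_3(q_0)-u)\ge2$ for all $u$ in the corresponding set $\mathcal V$. By compactness we can then choose $\gamma$ so large that
$$n\cdot\nabla_q\varepsilon_\nu+\gamma|\nabla_p\varepsilon_\nu|^2>1\quad\text{on }\{p:\varepsilon_\nu(p,q_0)=E\}.$$
We claim that $\mathsf C(q_0)+M(\mathsf h(q_0)-E)^2\ge\frac12$ for some constant $M$.

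If not, there are unit vectors $\psi_j$ with $(\mathsf h(q_0)-E)\psi_j\to0$ and $\langle\psi_j,\mathsf C\psi_j\rangle\le\frac12$. Passing to a subsequence, write $\psi_j=\psi+r_j$ with $r_j\rightharpoonup0$ and $\mathsf h(q_0)\psi=E\psi$. The virial theorem gives
$$\langle\psi,\mathsf C\psi\rangle=\langle\psi,n\cdot\nabla_q\mathsf h\,\psi\rangle\ge2\|\psi\|^2.$$
Local compactness gives $r_j\to0$ in $L^2_{-1}$. Hence $(\varepsilon_\nu-E)\Pi_\nu r_j\to0$, and $\langle r_j,\mathsf Cr_j\rangle\ge\|r_j\|^2-o(1)$. Therefore $\liminf\langle\psi_j,\mathsf C\psi_j\rangle\ge1$, a contradiction.

By continuity,
$$\mathsf C(q)+2M(\mathsf h(q)-E)^2\ge\tfrac14\quad\text{for }q\text{ near }q_0. \tag{14}$$

*Conclusion.* Suppose $E$ belongs to no critical pair. Patch the constants $(n,\gamma)$ by a partition of unity on the compact set $\{q:\operatorname{dist}(E,\operatorname{spec}\mathsf h(q))\le1\}$. By linearity, (14) holds on this set, and (13) follows for small $I$.

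Now let $E$ be arbitrary, and suppose $H_a\Psi=E\Psi$. Every $\varphi(q)\Psi$ with $\varphi$ bounded satisfies the same equation. By the virial theorem and (14), $\Psi$ vanishes near every noncritical $q_0$. Hence $\Psi=0$. Mourre's theorem [1, Ch. 7] gives absolute continuity outside a countable set, and therefore everywhere. ∎

## 4. The bracket condition

Say that $E$ satisfies **(B)** if the following holds for every band $\nu$, all pairs $a\ne b$, and every point of $\{\varepsilon_\nu=E\}$:

> $d\varepsilon_\nu\ne0$, and the Lie algebra generated by $\mathcal X_a\cup\mathcal X_b$ spans $\ker d\varepsilon_\nu$.

Since $\varepsilon_\nu$ is proper, this is an open condition on $E$.

**Lemma 5.** *For almost every $K$, condition (B) holds outside a countable set of energies.*

*Proof.* Discard the critical values of $\varepsilon=\varepsilon_\nu$. Suppose the Lie algebra has rank at most $2d-2$ at a point of $\{\varepsilon=E\}$.

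By Nagano's theorem [20], a Lie algebra of analytic vector fields has an integral manifold $O$ through each point. At every point of $O$, the tangent space is the span of the fields. Here $\dim O\le 2d-2$.

At the given point, say $v^a\ne0$. Then $O$ contains a piece of an $a$-collision manifold. On that piece $q$ is constant, so $v^b\not\equiv0$ by (H′). Move to a point where both $v^a$ and $v^b$ are nonzero. Near it,
$$TO=(v^a)^\perp\times(v^b)^\perp.$$
The projections of $O$ to the variables $p$ and $q$ have constant rank $d-1$. Hence locally $O=S\times S'$, a product of hypersurfaces.

Fix $q\in S'$. For every $p\in S$, the vector $v^b(p,q)$ is normal to $S'$ at $q$. Therefore
$$p\mapsto\nabla\omega_2(K-p-q)\ \text{ maps }S\text{ into a line through }\nabla\omega_3(q). \tag{15}$$
For $d\ge3$ this contradicts (H′), for every $K$.

Let $d=2$, and regard $(p_1,p_2,p_3)\in\mathbb M^3$ as independent variables. The single field $X\in\mathcal X_a$ involves only $(p_1,p_2)$. Put
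$$u=X\nabla\omega_2,\qquad\Delta=u\wedge Xu.$$

We first show that $\Delta\not\equiv0$. By (H), the minima of $\omega_1$ and $\omega_2$ are isolated. Let $w$ be a small common regular value of their gradients. Minimizing $\omega_j(p)-w\cdot p$ locally gives points $p_1,p_2$ with gradient $w$ and positive definite Hessians. With $k=p_1+p_2$, the function $\omega_1(p)+\omega_2(k-p)$ has a nondegenerate minimum at $p_1$, so the nearby orbits of $X$ are closed curves. The local diffeomorphism $\nabla\omega_2$ maps them to regular closed curves, which cannot have identically zero curvature. Thus $\Delta\not\equiv0$.

Now consider the semianalytic set
$$\mathcal Z=\{\Delta=0,\ u\ne0,\ u\wedge(\nabla\omega_3(p_3)-\nabla\omega_2(p_2))=0\}\subset\mathbb M^3.$$
The first equation confines $(p_1,p_2)$ to a set of dimension at most $3$. By (H′), the last equation then confines $p_3$ to a set of dimension at most $1$. So $\dim\mathcal Z\le4$.

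By (15) and (H′), $\mathcal Z$ contains a nonempty open subset of $S\times S'$. The map $(K,E):\mathcal Z\to\mathbb M\times\mathbb R$ therefore has a fibre of dimension at least $2$ over each bad value. Decompose $\mathcal Z$ into pieces on which this map has constant rank. Each bad value is attained on a piece of rank at most $2$.

The bad values thus lie in countably many submanifolds of dimension at most $2$. By Sard's theorem, for almost every $K$ these meet $\{K\}\times\mathbb R$ in a countable set. ∎

**Standing choices.** From now on, $K$ is fixed so that Lemmas 4 and 5 hold. Call a bounded open interval $I$ *good* if (B) holds on $\bar I$, and (13) holds on $I$ for all four $H_a$ with operators $A_a$ as in Lemma 4. The complement $\mathcal T$ of the union of the good intervals is closed and countable. In §§5–6 we fix a good interval $I$.

## 5. There is no second collision

**Proposition 6.** *Let $0<c_1<C_1$, $\zeta\in C_c^\infty(\{c_1<|y|<C_1\})$ and $\tilde\chi\in C_c^\infty(I)$. There are $c_2>0$ and $\kappa\in(0,1]$ such that, for pairs $a\ne b$, $\rho\ge1$ and $|\tau|\le c_2\rho$,*
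$$\|D_b(\tau)\,\zeta(x/\rho)\,\tilde\chi(H_0)w\|\le C\rho^{-\kappa}N_a(w).$$

*Proof.* We may assume that $\rho$ is large. Fix a band $\nu$, and put $\varepsilon=\varepsilon_\nu$ and $D=D_b(\tau)\Pi_\nu$. Take $c_2\le c_1/(4\sup|v|)$. Define
$$n_a(u)=\|u\|+\sum_{X\in\mathcal X_a}\|\widehat Xu\|,$$
and define $n_b$ likewise. Since $[\widehat X,\Pi_\nu]$ is bounded, $n_a(\Pi_\nu w)\le CN_a(w)$. In the same way, (8) gives
$$n_b(D^*u)\le C_\delta\rho^\delta\|u\|\quad\text{for every }\delta>0. \tag{16}$$

Let $\mathcal K=\{c_1\le|y|\le C_1\}\times\varepsilon^{-1}(\bar I)$, a compact set. For a real smooth $g(y,\xi)$ supported in $\mathcal K$, let $\operatorname{Op}(g)$ be the operator with kernel
$$(2\pi)^{-2d}\int e^{i(x-x')\cdot\xi}g(x'/\rho,\xi)\,d\xi.$$
Write $\ell_X=X(\xi)\cdot y$ and $\{f,g\}=\partial_\xi f\cdot\partial_yg-\partial_yf\cdot\partial_\xi g$. We use the standard semiclassical calculus [27, Ch. 4–5]:
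$$\operatorname{Op}(g)\operatorname{Op}(g')=\operatorname{Op}(gg')+O(\rho^{-1}),\qquad\operatorname{Op}(g)^*=\operatorname{Op}(g)+O(\rho^{-1}),$$
$$\rho^{-1}\widehat X\operatorname{Op}(g)=\operatorname{Op}(\ell_Xg)+O(\rho^{-1}),\qquad i[\widehat X,\operatorname{Op}(g)]=\operatorname{Op}(\{\ell_X,g\})+O(\rho^{-1}),$$
$$\|\operatorname{Op}(g)\|\le C\sup|g|+O(\rho^{-1/2}).$$
The constants in the remainders are bounded by a fixed $C^k$ norm of each symbol.

Let $\mathcal I$ be the set of real smooth functions $s(y,\xi)$ for which there are $\kappa>0$, $k$ and $C$ such that
$$\|D\operatorname{Op}(sg)u\|\le C\rho^{-\kappa}\|g\|_{C^k}\,n_a(u) \tag{17}$$
for all $u$, all admissible $\rho,\tau$, and all real $g$ supported in $\mathcal K$. This set is an ideal.

It suffices to prove that $1\in\mathcal I$. We can then take $g=\zeta(y)\tilde\chi(\varepsilon)$ and $u=\Pi_\nu w$, and sum over $\nu$; reordering the factors costs $O(\rho^{-1})$.

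*Step 1: $\ell_X\in\mathcal I$ for $X\in\mathcal X_a\cup\mathcal X_b$.* Modulo $O(\rho^{-1})$, the operator $\operatorname{Op}(\ell_Xg)$ equals both $\rho^{-1}\operatorname{Op}(g)\widehat X$ and $\rho^{-1}\widehat X\operatorname{Op}(g)$. For $X\in\mathcal X_a$ use the first form. For $X\in\mathcal X_b$ use the second form and (16).

*Step 2: if $s\in\mathcal I$ and $X\in\mathcal X_a\cup\mathcal X_b$, then $s'=\{\ell_X,s\}\in\mathcal I$.* Normalize $g$ in a sufficiently high $C^k$ norm. For $0<\sigma<1$ put
$$\beta=(1+s^2/\sigma^2)^{-1/2},\qquad r=g^2s'\,\sigma\arctan(s/\sigma).$$
Then
$$\{\ell_X,r\}=(gs'\beta)^2+\sigma\arctan(s/\sigma)\,\{\ell_X,g^2s'\}.$$
Both $r$ and the last term are $O(\sigma)$ in the supremum norm. Moreover,
$$|\langle u,[\widehat X,\operatorname{Op}(r)]u\rangle|\le2\|\operatorname{Op}(r)\|\,\|u\|\,\|\widehat Xu\|.$$
The calculus therefore gives, for some fixed $k'$,
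$$\|\operatorname{Op}(gs'\beta)u\|^2+\|\operatorname{Op}(gs'\beta)^*u\|^2\le C\big(\sigma+\rho^{-1/2}\sigma^{-k'}\big)\big(\|u\|+\|\widehat Xu\|\big)^2.$$
If $X\in\mathcal X_a$ we apply this to $u$. If $X\in\mathcal X_b$ we apply it on the range of $D^*$ and use (16).

The remaining symbol is $gs'(1-\beta)=s\cdot gs'(1-\beta)/s$. The second factor is smooth, with derivatives bounded by powers of $\sigma^{-1}$, so (17) for $s$ applies. Altogether, after increasing $k'$,
$$\|D\operatorname{Op}(s'g)u\|\le C_\delta\Big[\rho^\delta\big(\sigma+\rho^{-1/2}\sigma^{-k'}\big)^{1/2}+\rho^{-\kappa}\sigma^{-k'}\Big]n_a(u).$$
Choose $\sigma=\rho^{-\eta}$ with $\eta$ small, and then $\delta=\eta/4$. This proves Step 2.

*Step 3: $|y\wedge v|^2\in\mathcal I$.* We have $\{\ell_X,\ell_Y\}=-\ell_{[X,Y]}$. By Steps 1 and 2, $\ell_Y\in\mathcal I$ for every $Y$ in the Lie algebra. By (B) and a partition of unity, the same holds for every smooth field $Y$ with $Y\varepsilon=0$. Each component of $y\wedge v$ is such an $\ell_Y$.

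*Step 4: $s=|v^b|^2\in\mathcal I$.* The geometric reason is that a ray from the origin with $v^b\neq0$ does not meet $\{x^b=0\}$ again.

Let $\vartheta\in C_c^\infty((-1,1))$ equal $1$ on $[-\frac12,\frac12]$, and let $\sigma=\rho^{-\eta}$. Put $\vartheta_1=\vartheta(s/\sigma^2)$ and $\vartheta_2=\vartheta(|y\wedge v|^2/\sigma^4)$. Split
$$sg=sg\vartheta_1+sg(1-\vartheta_1)(1-\vartheta_2)+sg(1-\vartheta_1)\vartheta_2=g_1+g_2+g_3.$$
We have $\sup|g_1|\le C\sigma^2$. The symbol $g_2$ is $|y\wedge v|^2$ times a symbol whose derivatives are bounded by powers of $\sigma^{-1}$. For small $\eta$, the norm bound and Step 3 show that both contribute a negative power of $\rho$.

On the support of $g_3$ we have $|v^b|\ge\sigma/\sqrt2$ and $|y\wedge v|\le\sigma^2$. Since $|v|$ is bounded below on $\mathcal K$, it follows that $y=\mu v+O(\sigma^2)$ with $|\mu|\ge2c_2$. Hence
$$|y^b+(t/\rho)v^b|\ge c_2\sigma/2\qquad\text{for }|t|\le c_2\rho.$$

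The kernel of $e^{-it\varepsilon}\operatorname{Op}(g_3)$ has phase $(x-x')\cdot\xi-t\varepsilon$. Take $\eta\le\frac1{10}$. For $|x^b|\le\sqrt\rho$, the gradient of this phase is at least $c\sigma(\rho+|x|)$, and its higher derivatives are $O(\rho)$. Each integration by parts gains a factor $C\sigma^{-5}(\rho+|x|)^{-1}$. After a fixed number of them, the Hilbert–Schmidt bound gives
$$\|1_{|x^b|\le\sqrt\rho}\,e^{-it\varepsilon}\operatorname{Op}(g_3)\|\le C\rho^{-2}.$$
Also $\|V_b\Pi_\nu1_{|x^b|>\sqrt\rho}\|=O(\rho^{-\infty})$. By Duhamel's formula,
$$\|D\operatorname{Op}(g_3)\|\le\int_{|t|\le c_2\rho}\|V_b\Pi_\nu e^{-it\varepsilon}\operatorname{Op}(g_3)\|\,dt\le C\rho^{-1}.$$

*Step 5: $1\in\mathcal I$.* On functions of $\xi$ we have $\{\ell_X,\cdot\}=-X$. So $\mathcal I$ contains all the functions $X_1\cdots X_m|v^b|^2$, with $m\ge0$ and $X_j\in\mathcal X_a$.

Suppose they all vanish at some $\xi\in\varepsilon^{-1}(\bar I)$. Then $v^b(\xi)=0$, so $v^a(\xi)\ne0$. By analyticity, $v^b$ vanishes near $\xi$ on the $a$-collision manifold through $\xi$. Then $\nabla\omega_2$ is constant on a hypersurface, contrary to (H).

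By compactness, a finite sum of squares of elements of $\mathcal I$ is positive on $\mathcal K$. Hence $1\in\mathcal I$. ∎

## 6. The motion far from the origin

Fix $\chi,\tilde\chi\in C_c^\infty(I;[0,1])$ with $\tilde\chi\chi=\chi$. Write $\mathcal U_a(t)=e^{-itH_a}\chi(H_a)$. In this section $R$ is large, $t\ge0$, and $\rho=R+t$.

**Lemma 7.** *There is $\zeta\in C_c^\infty(\mathbb R^{2d}\setminus\{0\})$ such that, with $Z=\zeta(x/\rho)$, the following hold for $a\in\{0,12,13,23\}$.*

*(a) If $\|f\|\le1$, $f$ is supported in $|x|\le4R$, and $t\ge R$, then $\|(1-Z)\,\mathcal U_a(\pm t)f\|\le CR/t$.*

*(b) Every unit vector $\phi$ supported in $R\le|x|<2R$ is a sum $f_a^++f_a^-$, where $\|f_a^\pm\|\le1$, $f_a^\pm$ is supported in $R/2\le|x|\le3R$, and*
$$\|(1-Z)\,\mathcal U_a(\pm t)f_a^\pm\|\le CR^{-1/2}\quad\text{for all }t\ge0.$$

*Proof.* We treat the sign $+$. For the other sign, replace $(H_a,A_a)$ by $(-H_a,-A_a)$.

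Write $A=A_a$, and let $4\theta$ be the constant in (13). We use the theorem of Hunziker, Sigal and Soffer [17, Theorem 1.1]. It states that a strict Mourre estimate, together with bounded iterated commutators, implies
$$\|1(A<\alpha+\theta't)\,\mathcal U_a(t)\,1(A\ge\alpha)\|=O(t^{-\infty}),$$
uniformly in $\alpha\in\mathbb R$, for each positive $\theta'$ below the Mourre constant. We take $\theta'=3\theta$ and $\alpha=-\theta t$.

Next we pass from $A$ to $x$. Let $\vartheta$ be a smooth step function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\Theta=\vartheta(A/\theta t)$. Let $J,J'$ be smooth cutoffs in $x/(ct)$, with $J=1$ on $|x|\le ct$ and $J'J=J$. If $c$ is small, (6) gives $\|1(A\ge\theta t)J'\|\le\frac12$. By (7),
$$\Theta J=1(A\ge\theta t)\,J'\,\Theta J+O(1/t).$$
Hence $\|\Theta J\|\le C/t$. We conclude that
$$\|1_{|x|\le ct}\,\mathcal U_a(t)f\|\le Ct^{-1}\|f\|+\|1(A<-\theta t)f\|. \tag{18}$$

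In both (a) and (b), the region $|x|\ge C\rho$ is controlled by (2). For (a), combine (18) with $\|Af\|\le CR$.

For (b), let $0\le\zeta_0\le1$ equal $1$ on $1\le|y|\le2$ and be supported in $\frac12\le|y|\le3$. Put
$$f_a^+=\zeta_0(x/R)\,\vartheta(A/\sqrt R)\phi,\qquad f_a^-=\zeta_0(x/R)\,\big(1-\vartheta(A/\sqrt R)\big)\phi.$$
By (7), omitting $\zeta_0$ changes these vectors by $O(R^{-1/2})$. For $t\le c'R$, with $c'$ small, use (2). For $t\ge c'R$ use (18). ∎

Fix this $\zeta$, with support in $\{c_1<|y|<C_1\}$. Take $c_2$ and $\kappa$ from Proposition 6, with $c_2\le c_0c_1/4$. Set
$$\lambda=R^{\kappa/2},\qquad T=R^{2/\kappa}.$$
In the definition of $F_a$, fix $m$ so large that $\lambda^{-2m}T\le R^{-1}$.

**Lemma 8.** *Let $a\ne b$ be pairs and $|\tau|\le c_2\rho$. Let $\|w\|\le1$, and suppose that $w=\tilde\chi(H_a)w$ or $w=\tilde\chi(H_0)w$. Put $\epsilon=\|(1-Z)w\|$. Then*
$$\|D_b(\tau)w\|\le C\big(\epsilon+\rho^{-\kappa}N_a(w)\big),\qquad\|D_b(\tau)F_aw\|\le C\big(\epsilon+R^{-\kappa/2}\big).$$

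*Proof.* Inserting $Z$ after $D_b(\tau)$ costs $O(\epsilon)$ in the first bound. By (9), it costs $O(\epsilon+\lambda^{-1})$ in the second.

Write $w=\tilde\chi(H_0)w+w'$. Proposition 6 handles the first term, since $F_a$ commutes with $H_0$ and $\rho^{-\kappa}N_a(F_aw)\le CR^{-\kappa/2}$.

The remainder $w'$ is either $0$ or $(\tilde\chi(H_a)-\tilde\chi(H_0))w$. Split $Z=Z'+Z''$ smoothly, with $Z'$ supported in $|x^b|\ge c_1\rho/4$ and $Z''$ in $|x^a|\ge c_1\rho/4$. By (3), both $D_b(\tau)Z'$ and $Z''w'$ are $O(\rho^{-\infty})$. Commuting $Z''$ through $F_a$ costs $O(\lambda^{-1})$. ∎

**Lemma 9 (late times).** *Let $\|f\|\le1$, with $f$ supported in $|x|\le4R$, and let $a\in\{0,12,13,23\}$. Then*
$$\|e^{it'H}\mathcal U_a(t')f-e^{itH}\mathcal U_a(t)f\|\le Ct^{-\kappa/2}\qquad(t'\ge t\ge T).$$
*The analogous bound holds for negative times.*

*Proof.* Let $w=\mathcal U_a(t)f$. For a pair $a$,
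$$\mathcal U_a(t)-\mathcal U_0(t)=\int\check\chi(s)D_a(t+s)\,ds. \tag{19}$$
By (6) and (8), $N_a(w)\le C(R+t^{\kappa/2})\le Ct^{\kappa/2}$. If $a=0$, this bound holds for the norms of all three pairs.

Let $0\le\tau\le c_2\rho$. By (4), Lemma 7(a) and Lemma 8,
$$\|(e^{-i\tau H}-e^{-i\tau H_a})w\|\le\sum_{b\ne a}\|D_b(\tau)w\|+CR/t\le Ct^{-\kappa/2}.$$
Summing over a geometric sequence of times proves the lemma. ∎

As $I$, $\chi$ and $f$ vary, the vectors $\chi(H_a)f$ span a dense subspace, because $H_a$ has no eigenvalues. Therefore the limits
$$W_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}$$
exist. Let $\mathcal H^\pm$ be the closed span of their four ranges. It reduces $H$ and is contained in $\mathcal H_{\rm ac}(H)$.

**Proposition 10.** *For every unit vector $\phi$ supported in $|x|\ge R$ there are vectors $\phi^\pm$, with $\|\phi^\pm\|\le C$, such that*
$$\|\chi(H)\phi-\phi^+-\phi^-\|+\operatorname{dist}(\phi^\pm,\mathcal H^\pm)+\sup_{t\ge0}\|1_{|x|\le c_1R}\,e^{\mp itH}\phi^\pm\|\le CR^{-\kappa/3}.$$

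*Proof.* First suppose that $\phi$ is supported in $R\le|x|<2R$. With the vectors of Lemma 7(b), define the single-scattering approximations
$$u^\pm(t)=u_0^\pm(t)+\sum_aF_a\big(u_a^\pm(t)-u_0^\pm(t)\big),\qquad u_a^\pm(t)=\mathcal U_a(\pm t)f_a^\pm,$$
and put $\phi^\pm=u^\pm(0)$. By (10), (19) and (4),
$$\phi^++\phi^-=\chi(H_0)\phi+\sum_aF_a\big(\chi(H_a)-\chi(H_0)\big)\phi=\chi(H)\phi+O(R^{-1}).$$

We now treat the sign $+$ and omit it. Write $\approx$ for equality up to $O(R^{-\kappa/2})$. By Lemma 7(b) and (9), $u(t)\approx Zu(t)$.

*Times up to $T$.* Let $0\le t\le T$ and $0\le\tau\le c_2\rho$. By Lemma 8, $D_b(\tau)F_a(u_a(t)-u_0(t))\approx0$ for $a\ne b$. By (10), $D_b(\tau)F_b\approx D_b(\tau)$. Hence $D_b(\tau)u(t)\approx D_b(\tau)u_b(t)$, and (4) gives
$$e^{-i\tau H}u(t)\approx e^{-i\tau H_0}u(t)+\sum_bD_b(\tau)u_b(t).$$
On the other hand, the filters commute with $H_0$, so we have exactly
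$$u(t+\tau)=e^{-i\tau H_0}u(t)+\sum_bF_bD_b(\tau)u_b(t).$$
By (10), $e^{-i\tau H}u(t)\approx u(t+\tau)$. The interval $[0,T]$ is covered by $O(\log R)$ such steps. Therefore
$$\|e^{-itH}\phi^+-u(t)\|\le CR^{-\kappa/3}\qquad(0\le t\le T). \tag{20}$$

*Times after $T$.* By (10) and (19), $(1-F_a)u_a(T)\approx\mathcal U_0(T)(1-F_a)f_a$. Thus
$$u(T)\approx\sum_a\mathcal U_a(T)f_a+\mathcal U_0(T)f',\qquad f'=f_0-\sum_a\big((1-F_a)f_a+F_af_0\big).$$
By (9), we may replace $f'$ by its restriction $f''$ to $|x|\le4R$. Lemma 9 applies to each of the four terms. Together with (20), it gives
$$e^{-itH}\phi^+=\sum_a\mathcal U_a(t)f_a+\mathcal U_0(t)f''+O(R^{-\kappa/3})\qquad(t\ge T). \tag{21}$$
Applying $e^{itH}$ and letting $t\to\infty$ bounds $\operatorname{dist}(\phi^+,\mathcal H^+)$. The bound on $|x|\le c_1R$ follows from (20), (21) and Lemma 7.

*General $\phi$.* Since $\phi^\pm\approx\zeta(x/R)\phi^\pm$, we may take $\phi^\pm$ to be supported in $c_1R\le|x|\le C_1R$. Now split a general $\phi$ into dyadic shells of radii $2^nR$, and add the resulting vectors. Their supports have bounded overlap, so the sums have norm at most $C$. The errors add up to at most $C\sum_n(2^nR)^{-\kappa/3}$. ∎

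## 7. Proof of Theorem 1

**The continuous subspace equals $\mathcal H^\pm$.** Suppose that $\mathcal H_{\rm c}(H)\ominus\mathcal H^+\ne\{0\}$. This space reduces $H$, and the countable set $\mathcal T$ carries no continuous spectral measure. So the space contains a unit vector $\psi$ with $\chi(H)\psi=\psi$, for some $\chi$ supported in a good interval.

By the RAGE theorem, for each $R$ there is $t\ge0$ such that $\psi_t=e^{-itH}\psi$ satisfies $\|1_{|x|<R}\psi_t\|\le1/R$. Apply Proposition 10 to $\phi=1_{|x|\ge R}\psi_t$. As $R\to\infty$,
$$1=\langle\psi_t,\chi(H)\phi\rangle+o(1)=\langle\psi_t,\phi^+\rangle+\langle\psi,e^{itH}\phi^-\rangle+o(1).$$
The first term on the right is $O(R^{-\kappa/3})$, because $\psi_t\perp\mathcal H^+$. The second is bounded by $C\|1_{|x|>c_1R}\psi\|+CR^{-\kappa/3}$. Both tend to zero, which is a contradiction.

The same argument applies to $\mathcal H^-$. Hence
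$$\mathcal H^\pm=\mathcal H_{\rm c}(H)=\mathcal H_{\rm ac}(H).$$

**Eigenvalues.** Let $\psi$ be a combination of eigenvectors whose eigenvalues lie in $\{\chi=1\}$. Then $\psi\perp\mathcal H^\pm$. With $\phi=1_{|x|\ge R}\psi$, Proposition 10 gives
$$\|\phi\|^2=\langle\psi,\chi(H)\phi\rangle\le CR^{-\kappa/3}\|\psi\|\|\phi\|.$$
For large $R$, the compact operator $1_{|x|<R}\chi(H)$ is therefore bounded below on the space of such $\psi$. That space is finite-dimensional.

**Identification of the channels.** For almost every $k$, the free bands of $h_a(k)$ are nonconstant analytic functions of $p$. For such $k$ the two-body wave operators exist, and their range is the whole continuous subspace. This is standard one-body theory [1, Ch. 7]. The fields $\nabla_pf_\nu$ give a Mourre estimate with compact error outside a discrete set of energies. The limiting absorption principle and Kato smoothness then give the assertion.

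Integrating over $q$, we find that $\operatorname{s-lim}_{t\to\pm\infty}e^{itH_a}e^{-itH_0}$ has range $\operatorname{Ran}(1-P_a)$. By the chain rule, $W_a^\pm(1-P_a)$ has the same range as $W_0^\pm$. Hence $\mathcal H^\pm$ is spanned by the ranges of the four operators $\Omega_a^\pm=W_a^\pm P_a$.

It remains to show that these ranges are orthogonal. For a pair $a$ and any $\phi$,
$$\lim_{r\to\infty}\sup_t\|1_{|x^a|>r}\,e^{-itH_a}P_a\phi\|=0. \tag{22}$$
So it suffices to show that $1_{|x^a|\le r}e^{-itH_b}P_b\to0$ strongly for $b\ne a$. For $b=0$ this follows from the absolute continuity of the free pair at almost every $k$. For a pair $b$ it follows from (22) for $b$, local compactness, and the absolute continuity of $H_b$.

This proves (1) in almost every fibre. By dominated convergence in $K$, the wave operators exist on the full Hilbert space and satisfy (1). ∎

## 8. Two examples

### Gapped graphene satisfies (H)

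With a staggered potential $\pm m$, $m\neq0$, the hexagonal lattice has two disjoint analytic bands
$$\omega=\pm\sqrt{m^2+|\alpha|^2},\qquad\alpha=1+e^{ip_1}+e^{ip_2}.$$
Here $p_1,p_2$ are the components of $p$.

Suppose a fibre $\{\nabla\omega=u\}$ is not discrete. Being semialgebraic in the sines and cosines, it contains an algebraic arc. Along this arc, $e^{ip_1}$, $e^{ip_2}$ and $\omega$ extend to meromorphic functions on a compact Riemann surface. The form $d\omega=u\cdot dp$ has at most simple poles, so $\omega$ has no poles and is constant. Thus $u\cdot p$ and $\nabla|\alpha|^2=2\omega u$ are constant on the arc.

The function $|\alpha|^2$ has only six critical points, so $u\ne0$. The arc is therefore a segment, with some direction $(s_1,s_2)$. Both $\sin p_1+\sin(p_1-p_2)$ and $\sin p_2-\sin(p_1-p_2)$ are constant on it. Comparing frequencies gives $|s_1|=|s_1-s_2|=|s_2|$. This forces $s_1=s_2=0$, a contradiction.

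### Proof of Proposition 2

Let $h_1=h_3=0$. Let particle 2 have two internal states $\pm$, and let it hop with amplitude $1$ along the first axis. Put $V_{13}=V_{123}=0$. The other two interactions act only when the pair lies on a line parallel to that axis. We write positions on such a line as integers.

- $V_{12}$ cancels the hops between $x_2-x_1=1$ and $x_2-x_1=0$. It couples the states $+$ and $-$ with amplitude $1$ when $x_2-x_1=1$.
- $V_{23}$ cancels the hop in state $+$ between $x_3-x_2=1$ and $0$, and the hop in state $-$ between $x_3-x_2=2$ and $1$. It couples $(x_2,+,x_3=x_2+1)$ to $(x_2,-,x_3=x_2+2)$ with amplitude $1$.

Take $x_1=0$. In the graph of $H$, the states $(x_2,\pm,x_3)$ given by
$$(1,+,2),\ (1,-,3),\ (1,+,3),\ (2,+,3),\ (2,-,4),\ (1,-,4),\ (1,+,4),\ \dots$$
form a half-infinite path. Along it, particle 2 bounces between the other two and pushes particle 3 outward.

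The path is joined to the rest of the graph by a single edge, and its adjacency operator is absolutely continuous. By the Kato–Rosenblum theorem, some orbit of $e^{-itH}$ runs to infinity along the path. On this orbit $x_3-x_1\to\infty$ in probability.

However, $x_3-x_1$ is conserved by $H_0$, $H_{12}$ and $H_{13}$, and it changes by at most $1$ under $H_{23}$. It also stays bounded in probability on $\operatorname{Ran}P$. The orbit is therefore orthogonal to $\operatorname{Ran}P$ and to every outgoing channel. ∎
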